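\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks[1]

\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\pv}{\operatorname{p.v.}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\e}{\varepsilon}
\newcommand{\hd}{\hat d}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We describe nonlocal minimal graphs along the whole boundary of their domain, in every dimension and for every $s\in(0,1)$. They are of class $C^{\frac2{3+s}}$ up to the boundary, their trace is globally $C^{1,\gamma}$, and the signed power $\frac{1-s}2$ of their jump is Lipschitz. Both explicit exponents are optimal.

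We also prove that the edge of the sticky region is of class $C^{1,\gamma}$ near its nondegenerate points, and we classify all nonlocal minimal graphs over a halfspace with affine exterior datum.
\end{abstract}

\title[Global boundary regularity of nonlocal minimal graphs]{Global boundary regularity of nonlocal minimal graphs and the edge of the sticky region}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\tableofcontents

\section{Introduction}

Nonlocal minimal surfaces, introduced in~\cite{CRS}, minimize a perimeter in which every point of a set interacts with every point of its complement. If the minimization takes place in a vertical cylinder and the exterior datum is a subgraph, then the minimizer is a subgraph too~\cite{DSV16}, and it is smooth inside the cylinder~\cite{CC}. However, it may fail to attain its datum: it can jump at the boundary and stick to the wall of the cylinder~\cite{DSV17}.

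The boundary of the domain is thus divided into a \emph{sticky region}, where the tangent plane is vertical, and a set of \emph{continuity points}, where one expects the tangent plane to be that of the datum. The two have so far been studied separately, and the estimates in the sticky region degenerate as the jump tends to zero. In this paper we prove estimates that are uniform across the transition, and we determine the rate at which the jump disappears.

Our setting is the following. Let $n\ge2$ and $s\in(0,1)$. The $s$-perimeter of $F\subseteq\R^{n+1}$ in an open set $U$ is
$$\operatorname{Per}_s(F,U):=\iint_{(F\times F^c)\setminus(U^c\times U^c)}\frac{dX\,dY}{|X-Y|^{n+1+s}}.$$
A measurable function $u:\R^n\to\R$ is an \emph{$s$-minimal graph} in an open set $\Omega\subseteq\R^n$ if it is locally bounded in $\Omega$ and its subgraph $E:=\{x_{n+1}<u(x)\}$ minimizes the $s$-perimeter in every bounded Lipschitz subset of $\Omega\times\R$.

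In the first three theorems, $\Omega$ is bounded and of class $C^{2,1}$, and $u=u_0$ outside $\Omega$, where $u_0$ is bounded in $\R^n$ and of class $C^{2,1}$ near $\partial\Omega$. The constants $C>0$ and $\gamma\in(0,1)$ depend only on $n$, $s$, $\Omega$, and these bounds on $u_0$. The \emph{jump} of $u$ at $x_0\in\partial\Omega$ is
$$j(x_0):=\lim_{\Omega\ni x\to x_0}u(x)-u_0(x_0).$$

\begin{theorem}[Optimal regularity up to the boundary]\label{T1}
The restriction of $u$ to $\Omega$ belongs to $C^{\frac2{3+s}}(\overline\Omega)$, its trace belongs to $C^{1,\gamma}(\partial\Omega)$, and both norms are bounded by $C$. Moreover, if $x_0$ is a point of $\partial\Omega$ closest to $x\in\Omega$, then
$$|\nabla u(x)|\le C\left(1+\frac{|j(x_0)|}{|x-x_0|}\right)^{\frac{1+s}{3+s}}.$$
The exponent $\frac2{3+s}$ cannot be increased near any point at which $j\ne0$.
\end{theorem}

\begin{theorem}[Size of the jump and expansion at continuity points]\label{T2}
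The function
$$\kappa:=\sign(j)\,|j|^{\frac{1-s}2}$$
is Lipschitz on $\partial\Omega$, with constant at most $C$. If $j(x_0)=0$, then there is $b(x_0)\in\R^n$, with $|b(x_0)|\le C$, such that for all $x\in\Omega$
\begin{equation}\label{EXP}
\Big|u(x)-u_0(x)-\dist(x,\partial\Omega)^{\frac{1+s}2}\;b(x_0)\cdot(x-x_0)\Big|\le C|x-x_0|^{\frac{3+s}2+\gamma}.
\end{equation}
Furthermore, the nonlocal mean curvature of $E$ vanishes at every point of the trace.
\end{theorem}

The vector $b(x_0)$ governs the shape of the sticky region near $x_0$.

\begin{theorem}[The edge of the sticky region]\label{T3}
Let $Z:=\{j=0\}\subseteq\partial\Omega$ and $x_0\in Z$.
\begin{itemize}
\item[(i)] Suppose that the component of $b(x_0)$ tangent to $\partial\Omega$ is not zero. Then, near $x_0$, the set $Z$ is an $(n-2)$-dimensional surface of class $C^{1,\gamma}$, the jump has opposite signs on its two sides, and $|j|$ is bounded above and below by positive multiples of $\dist(\cdot,Z)^{\frac2{1-s}}$.
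\item[(ii)] Otherwise, $j(x)=o\big(|x-x_0|^{\frac2{1-s}}\big)$ as $\partial\Omega\ni x\to x_0$.
\end{itemize}
\end{theorem}

These three results are local. If $u$ is bounded in a ball in which $\partial\Omega$ and $u_0$ are of class $C^{2,1}$, they hold in every smaller concentric ball, whatever $u$ does outside. In this local setting we give an example of case~(i), so the power $\frac{1-s}2$ in Theorem~\ref{T2} cannot be lowered. We make no claim about the best value of $\gamma$.

Our estimates are scale invariant. For this reason they also lead to a Bernstein-type theorem, with no restriction on the dimension or on the growth at infinity.

\begin{theorem}[Classification of nonlocal minimal graphs in a halfspace]\label{T4}
Let $\ell:\R^n\to\R$ be affine. Every $s$-minimal graph $u$ in $\{x_n>0\}$ with $u=\ell$ in $\{x_n\le0\}$ has the form
$$u(x)=\ell(x)+v(x_n),$$
and $j:=v(0^+)$ is finite. For each $j\in\R$ there is exactly one such graph. If $j=0$, then $u=\ell$. If $j\ne0$, then $v$ is monotone and $v(Rt)/v(R)\to t^{\frac{1+s}2}$ as $R\to+\infty$, for all $t>0$.
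\end{theorem}

Let us compare these statements with what was known. Caffarelli, De Silva and Savin~\cite{CDS} proved that $\partial E$ is of class $C^{1,\frac{1+s}2}$ near a point of stickiness. For $n=1$, where the boundary is discrete and there is no transition, Dipierro, Savin and Valdinoci~\cite{DSV20a} proved that continuity implies differentiability and that the equation holds up to the boundary. In~\cite{DSV20b} they treated continuity points for $n=2$, a flat boundary and a locally vanishing datum. They also observed there that the coexistence of vertical and horizontal tangent planes rules out $C^1$ regularity of the surface at the transition.

The closest work, and our starting point, is their recent paper~\cite{DSV26}. It proves that the trace is $C^{1,\gamma}$ near each point of stickiness, with constants that depend on the jump. For a flat boundary and a locally vanishing datum, it also proves that $|u(x)|\le C|x-x_0|^{\frac{3+s}2}$ at continuity points in every dimension, through the triviality of homogeneous graphs in a halfspace. These results leave open whether the slope of the trace stays bounded as one approaches a continuity point. Theorems~\ref{T1} and~\ref{T2} settle this, for curved boundaries and general data, and Theorem~\ref{T4} removes the homogeneity assumption. To our knowledge, the rate $\frac2{1-s}$ along the boundary and the regularity of the edge are new even for $n=2$. Theorem~\ref{T4} should also be contrasted with the classical case, in which a minimal graph over a halfspace with affine boundary values is affine~\cite{EW}.

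The proofs are organized around one length, the distance $D$ from a point of the graph to the graph of the exterior datum. We first show that at scale $D$ the surface is always a controlled $C^{1,\frac{1+s}2}$ graph, either over the horizontal plane or over the wall. The derivatives of $u$ then solve a linear equation in which the exterior datum acts as a killing term of size $D^{-1-s}$. This gives a maximum principle that is valid up to the wall, although the equation degenerates there.

The sharp exponent comes from a barrier built on the domain obtained by pushing $\partial\Omega$ outwards by a large multiple of $|j|$. Heuristically, $u-u_0$ behaves like $a\dist(\cdot,\partial\Omega)^{\frac{1+s}2}$ until its slope is of order one, and this happens at distance $|a|^{\frac2{1-s}}$ from the boundary.

Several ingredients come from earlier work. The idea of controlling the trace by a boundary Harnack inequality for the ratio of two components of the normal is due to~\cite{DSV26}, and it is closely related to~\cite{RS19}. We include a short proof because we need uniform constants. The use of the vertical component of the normal as a supersolution goes back to~\cite{CC}. Barriers given by powers of a $C^{1,\gamma}$ defining function appear in~\cite{RS17}, and the alternative in Theorem~\ref{T3} is modeled on the one for nonlocal obstacle problems in~\cite{CRoS}.

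\section{The local setting and the differentiated equation}

\subsection{Notation}
We set
$$\sigma:=\frac{1+s}2,\qquad K(X):=|X|^{-n-2\sigma}\quad\text{for }X\in\R^{n+1},$$
so that $2\sigma-1=s$. We write $x=(x',x_n)\in\R^{n-1}\times\R$. Balls in $\R^n$ and $\R^{n+1}$ are denoted by $B_r$ and $\BB_r$. Given $x,y\in\R^n$, the corresponding points of the graph are $X=(x,u(x))$ and $Y=(y,u(y))$. In surface and volume integrals, $Y$ is the variable of integration and $y$ is its projection. We let $\Sigma:=\partial E$, with outer normal $\nu$.

After a horizontal rigid motion and a dilation, every boundary point has a neighborhood in which the following holds for some $\Lambda\ge1$.

\begin{itemize}
\item[(H)] $\Omega=\{d>0\}$, where $d(x):=x_n-\varphi(x')$, $\varphi(0)=0$, and $|\nabla\varphi|\le\frac1{10}$. The derivatives of $\varphi$ of orders $2,3$ and those of $u_0$ of orders $1,2,3$ are bounded by $\Lambda$. The function $u$ is an $s$-minimal graph in $\Omega\cap B_8$, $u=u_0$ in $B_8\setminus\Omega$, and $|u-u_0|\le\Lambda$ in $B_8$.
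\end{itemize}
We assume (H) unless otherwise stated. Constants depend only on $n$, $s$, $\Lambda$, and $f\approx g$ means $cg\le f\le Cg$. An estimate proved in $B_1$ under (H) extends to $B_6$ by covering, and we use this without comment. We refer to the setting of Theorem~\ref{T4}, with $|\nabla\ell|\le\Lambda$, as the \emph{flat case}. It is invariant under all dilations.

We define
$$v:=u-u_0,\qquad D:=d+|v|\ \text{ in }\Omega,\qquad \tau:=(e,\,e\cdot\nabla\varphi),$$
where $e$ is an arbitrary unit vector of $\R^{n-1}$. Thus $\tau\cdot\nabla d=0$. For $\bar x\in\Omega\cap B_7$, let
$$\BB(\bar x):=\BB_{c_1D(\bar x)}(\bar X),\qquad c_1:=\frac1{4(8+\Lambda)}.$$
This ball does not meet the graph of $u_0$ over $\Omega^c$. If $y\in\Omega$ and $Y\in\BB(\bar x)$, then both $D(y)-D(\bar x)$ and $v(y)-v(\bar x)$ are at most $D(\bar x)/4$ in absolute value.

We say that $\Sigma$ is \emph{regular at $X$ at scale $r$} if $\Sigma\cap\BB_r(X)$, dilated by $1/r$, is in some coordinates a graph with $C^{1,\sigma}$ norm at most $C$.

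\subsection{Known results}
We use the following facts.

\begin{itemize}
\item[(R1)] An $s$-minimal graph is smooth in its domain. If it is $s$-minimal in $B_{2r}$ and its oscillation there is at most $Mr$, then $|\nabla^ku|\le C(n,s,k,M)\,r^{1-k}$ in $B_{r/2}$ for all $k\ge1$. The gradient bound is~\cite[Theorem~1.1]{CC}, and the higher bounds follow from it by~\cite{CRS,FV,BFV}.

\item[(R2)] Let $F$ minimize the $s$-perimeter in $\BB_1$ among the sets containing $\mathcal O\cap\BB_1$, where $\mathcal O$ is a $C^2$ domain, and let $0\in\partial F\cap\partial\mathcal O$. Then $\partial F\cap\BB_{\delta_0}$ is a $C^{1,\sigma}$ graph. Both $\delta_0$ and the norm of this graph are controlled by $n$, $s$, and the $C^2$ norm of $\partial\mathcal O$. See~\cite[Theorem~1.1]{CDS} and its proof.

\item[(R3)] Let $L_kf(x):=\pv\int(f(x+y)-f(x))k(y)\,dy$, where $k(y)=|Ay|^{-n-2\sigma}$ and $A$ is an invertible matrix. Let $f$ be bounded, with $f=0$ in $\{x_n\le0\}$ and $L_kf=P$ in $B_1\cap\{x_n>0\}$. Then, for $\alpha:=\frac{1-\sigma}2$, the $C^{1,\alpha}$ norm of $f/x_n^\sigma$ in $B_{1/2}\cap\{x_n>0\}$ is at most $C(\|f\|_{L^\infty}+\|P\|_{C^{0,1}})$. See~\cite[Theorem~1.4]{AR} and also~\cite{Gr}.

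\item[(R4)] In a bounded Lipschitz domain, every locally bounded exterior datum gives a unique $s$-minimal graph, and ordered data give ordered graphs~\cite{CL}. Local $L^1$ limits of minimizers are minimizers in the interior~\cite{CRS}. In a Lipschitz domain, interior minimality is equivalent to minimality up to the boundary~\cite{Lo}.
\end{itemize}

We also use the following regularization. If $h_0\ge0$ is Lipschitz in $\R^n$, there is a Lipschitz function $h\approx h_0$, smooth where it is positive, with
\begin{equation}\label{REG}
|\nabla h|+h\,|\nabla^2h|\le C.
\end{equation}
Indeed, one takes the regularized distance~\cite[Chapter~VI]{St} from $\{(x,t):t\ge h_0(x)\}$ and restricts it to $\{t=0\}$.

\subsection{The equation and its derivative}
At points of $\Sigma$ over $\Omega$, the nonlocal mean curvature $\pv\int(\chi_{E^c}-\chi_E)(Y)K(X-Y)\,dY$ vanishes. Since halfspaces have zero curvature, this means that, for any linear function $\ell$,
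\begin{equation}\label{EQ}
\pv\int_{\R^n}\int_{\ell(y-x)}^{u(y)-u(x)}K(y-x,t)\,dt\,dy=0 .
\end{equation}

Let $T$ be tangent to $\Sigma$ at such a point $X$. Let $\zeta\in C^\infty_c(\R^{n+1})$ be equal to $1$ near $X$, and suppose that $E$ has finite perimeter near the support of $\zeta$. Then
\begin{equation}\label{DEQ}
\pv\int_\Sigma T\cdot\nu(Y)\,K(X-Y)\,\zeta(Y)\,d\HH^n_Y+\int_ET\cdot\nabla_Y\big[(1-\zeta(Y))K(X-Y)\big]\,dY=0.
\end{equation}
This is the tangential derivative of the curvature, as in~\cite[Proposition~4.1]{CC}. To obtain this form, take $\zeta$ supported where $\Sigma$ is smooth and differentiate the part containing $1-\zeta$ under the integral sign. By the divergence theorem, the left-hand side does not depend on $\zeta$. Note also that, by Fubini's theorem,
\begin{equation}\label{VERT}
\int_E\partial_{Y_{n+1}}\big[(1-\zeta(Y))K(X-Y)\big]\,dY=\int_{\R^n}(1-\zeta(Y))K(X-Y)\,dy.
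\end{equation}

Finally, suppose that $\Sigma$ is regular at $X$ at scale $r$ and that $V$ is a $C^{1,1}$ vector field with $V(X)=0$. Then
\begin{equation}\label{CANC}
\left|\pv\int_{\Sigma\cap\BB_r(X)}V\cdot\nu\,K(X-Y)\,d\HH^n_Y\right|\le Cr^{-s}\big(|\nabla V(X)|+r\|\nabla^2V\|_{L^\infty(\BB_r(X))}\big),
\end{equation}
and the same holds with a smooth cutoff at scale $r$. Indeed, in graph coordinates the leading part of the integrand is odd. The remainder gains a factor $(|X-Y|/r)^\sigma$, which makes it integrable because $\sigma>s$.

\section{Uniform estimates where the graph is close to the wall}\label{S3}

This section is devoted to the next statement. Given a small constant $\e_*$, we call a point $\bar x\in\Omega$ \emph{steep} if $d(\bar x)\le\e_*D(\bar x)$. No contact between $\Sigma$ and the wall is assumed.

\begin{proposition}\label{STEEP}
There are $c_*,\gamma>0$ and $\e_*\in(0,c_*/4)$ with the following property. Let $\bar x\in\Omega\cap B_7$ be steep, $\bar D:=D(\bar x)$, and $U:=\Omega\cap B_{c_*\bar D}(\bar x)$. Then $\Sigma$ is regular at $\bar X$ at scale $c_*\bar D$, the function $u|_U$ extends continuously to $\overline U$, and for $x,y\in U$
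\begin{gather*}
|v(x)-v(\bar x)|\le\frac{\bar D}4,\qquad \sign(v(\bar x))\,\partial_nu(x)\approx\Big(\frac{\bar D}{d(x)}\Big)^{\frac\sigma{1+\sigma}},\\
|\tau\cdot\nabla u(x)|\le C,\qquad|\tau\cdot\nabla u(x)-\tau\cdot\nabla u(y)|\le C\Big(\frac{|x-y|}{\bar D}\Big)^\gamma.
\end{gather*}
\end{proposition}

The proof uses the bound on $|v|$ only at $\bar x$. By scaling, the proposition therefore holds at every steep point in the flat case. Replacing $u$ with $-u$, we assume that $v(\bar x)>0$.

\subsection{Reduction to an obstacle problem}\label{S31}
We use $z:=(x',x_{n+1})\in\R^n$ as coordinates along the wall, so that $z_n=x_{n+1}$. Dilate so that $\BB(\bar x)$ has radius $1$. This ball lies above the graph of $u_0$, so in it $E^c$ minimizes among the sets containing $\{d<0\}$.

To create a contact point, take $\delta$ small and $\phi\in C_c^\infty(B_\delta(\bar z))$ with $0\le\phi\le1=\phi(\bar z)$. Let $t\ge0$ be the largest number for which $\{d<t\phi(z)\}\cap\BB(\bar x)\subseteq E^c$. Then $t\le d(\bar x)\le C\e_*$, and this new obstacle touches $\Sigma$ within distance $2\delta$ of $\bar X$. The set $E^c$ still minimizes among the sets containing it. If $\e_*$ is small with respect to $\delta^2$, the $C^2$ norm of the obstacle is bounded independently of $\delta$, and (R2) applies.

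We now fix $\delta$ small, move the origin to $(\bar x',\varphi(\bar x'),u(\bar x))$, and dilate by $1/\delta$. We keep the same names for the rescaled objects. Then $\bar D\approx1$, the cylinder $Q:=\{|z|<4,\ |x_n|<4\}$ lies in the concentric half of $\BB(\bar x)$, and
$$E\cap Q=\{x_n>\psi(z)\}\cap Q,\qquad\|\psi\|_{C^{1,\sigma}(B_4)}\le C,\qquad|\nabla\psi|\le\tfrac12.$$
Set
$$\Phi:=\psi-\varphi\ge0,\qquad G:=\{\Phi>0\},\qquad p:=\partial_{z_n}\Phi,\qquad q:=e\cdot\nabla_{z'}\Phi.$$
We have $0<\Phi(0)\le C\e_*$. Outside $G$, $p=q=0$. In $G$, by (R1), the function $\psi$ is smooth and $p>0$, and at corresponding points
\begin{equation}\label{INV}
\partial_nu=\frac1p,\qquad\tau\cdot\nabla u=-\frac qp.
\end{equation}
No constant in the rest of this section depends on $\e_*$.

For $z\in B_2$, let
$$Lf(z):=\pv\int_{B_3}\big(f(y)-f(z)\big)\,k(z,y)\,dy,\qquad k(z,y):=K\big(y-z,\psi(y)-\psi(z)\big).$$
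With $k_z(y):=K(y,\nabla\psi(z)\cdot y)$, we have
\begin{equation}\label{KZ}
k(z,y)\approx|y-z|^{-n-2\sigma},\qquad|k(z,y)-k_z(y-z)|\le C|y-z|^{-n-\sigma}.
\end{equation}
Hence, for $r\le1$,
\begin{equation}\label{LSM}
\left|\pv\int_{B_r(z)}\big(f(y)-f(z)\big)k(z,y)\,dy\right|\le Cr^{-s}\big(|\nabla f(z)|+r\|\nabla^2f\|_{L^\infty(B_r(z))}\big).
\end{equation}
In particular, $|L\phi|\le Cr^{-2\sigma}$ for a cutoff function $\phi$ at scale $r$.

We apply~\eqref{DEQ} with $\zeta$ supported in $Q$ and equal to $1$ in $\{|z|\le3,\ |x_n|\le3\}$. We take $T:=\omega+\partial_\omega\psi(z)\,e_n$, where $\omega$ is a direction in the $z$-space, so that $T\cdot\nu\,d\HH^n=(\partial_\omega\psi(y)-\partial_\omega\psi(z))\,dy$. The volume term is bounded. When $\omega$ is vertical, this term is at least $c-Cp(z)$, by~\eqref{VERT} and because the graph of $u_0$ over $\Omega^c$ lies at bounded distance. Since $\nabla\varphi\in C^{1,1}$, we conclude that
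\begin{equation}\label{PQ}
|Lp|+|Lq|\le C\qquad\text{and}\qquad Lp\le Cp-c\qquad\text{in }G\cap B_2.
\end{equation}

\subsection{A cone of monotonicity}
Let
$$I(z_0,r):=1+\int_{B_3}\frac{p(y)\,dy}{(r+|y-z_0|)^{n+2\sigma}}.$$

\begin{lemma}\label{LOW}
If $\overline{B_{2r}(z_0)}\subseteq G\cap B_2$, then $p\ge c\,r^{2\sigma}I(z_0,r)$ in $B_r(z_0)$.
\end{lemma}

\begin{proof}
Let $\phi$ be a cutoff supported in $B_{2r}(z_0)$ and equal to $1$ in $B_r(z_0)$. Let $t$ be the largest number with $t\phi\le p$. At a contact point $z\in B_{2r}(z_0)$,
$$c\big(I(z_0,r)-1\big)-Ctr^{-2\sigma}\le L(p-t\phi)(z)\le Ct-c+Ctr^{-2\sigma}.$$
Hence $t\ge cr^{2\sigma}I(z_0,r)$.
\end{proof}

\begin{lemma}\label{CONE}
There is a constant $A\ge1$ such that $|q|\le Ap$ in $B_{3/2}$.
\end{lemma}

\begin{proof}
The function $\xi:=Ap-q$ satisfies $\xi\ge-1$. If $\xi(z_0)<0$ for some $z_0\in B_{3/2}$, then $\xi+4|z-z_0|^2$ has a negative minimum in $B_3$ at some $z\in G\cap B_2$. There $Ap<1$, and~\eqref{PQ} gives $-C\le L\xi(z)\le C-cA$. This is impossible for $A$ large. The same argument applies to $-q$.
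\end{proof}

Thus $\Phi$ is nondecreasing in $B_{3/2}$ along the cone of directions $\{z_n\ge A|z'|\}$. If $\overline{B_{2r}}\subseteq G$, Lemma~\ref{LOW} gives $C\e_*\ge\Phi(0)\ge cr^{1+2\sigma}$. So, for $\e_*$ small, $\Phi$ vanishes somewhere in $B_a$, where $a:=1/(20A)$. Since $0\in G$, it follows that
\begin{equation}\label{GRAPH}
G=\{z_n>g(z')\}\quad\text{in }\{|z'|<a,\ |z_n|<1\},
\end{equation}
where $g$ is $A$-Lipschitz and $|g|\le\frac15$.

By Lemma~\ref{LOW} again, $\Phi(z',\frac12)\ge c_2$ for $|z'|<a$ and some constant $c_2>0$. Consequently, if $|x'|<a$ and $0<d(x)<c_2$, then
\begin{equation}\label{UINV}
u(x)\text{ is the unique }z_n\in\big(g(x'),\tfrac12\big)\text{ such that }\Phi(x',z_n)=d(x).
\end{equation}

\subsection{A boundary Harnack inequality with uniform constants}

\begin{lemma}\label{BH}
There is $\gamma\in(0,\frac14]$ such that $\|q/p\|_{C^\gamma(G\cap B_1)}\le C$.
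\end{lemma}

\begin{proof}
Fix $z_0\in G\cap B_1$, let $r\le r_0:=\frac1{10}$, and write $I(r):=I(z_0,r)$. By Lemma~\ref{CONE}, there is a ball $B^r$ of radius $cr$ whose closed double lies in $G\cap B_r(z_0)$. Lemma~\ref{LOW} gives
\begin{equation}\label{BH1}
p\ge cr^{2\sigma}I(r)\quad\text{in }B^r.
\end{equation}
Hence $I(r/2)\ge(1+c)I(r)$, and for some $\beta>0$
\begin{equation}\label{BH2}
I(r)\le C(r'/r)^\beta I(r')\qquad\text{for }r'\le r\le r_0.
\end{equation}

Next we claim that
\begin{equation}\label{BH3}
p\le Cr^{2\sigma}I(r)\quad\text{in }B_{3r}(z_0).
\end{equation}
We argue as in~\cite[Section~5]{CS}. Let $m$ be the smallest number such that $p\le m(16-|z-z_0|^2/r^2)^{-n}$ in $B_{4r}(z_0)$. Let $z\in G$ be a contact point and let $tr$ be its distance from $\partial B_{4r}(z_0)$, so that $p(z)\approx mt^{-n}$. For $\theta$ small, set $\bar r:=\theta tr$. In $B_{\bar r}(z)$ we apply~\eqref{LSM} to the test function, and outside this ball we use~\eqref{KZ}. We obtain
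$$-C\le Lp(z)\le(C\theta-c)\,p(z)\,\bar r^{-2\sigma}+C(\theta t)^{-n-2\sigma}I(r).$$
Fixing $\theta$, we get $p(z)\le Ct^{-n}r^{2\sigma}I(r)$. Thus $m\le Cr^{2\sigma}I(r)$, which proves~\eqref{BH3}.

Now let $\theta,\eta$ be new small constants and $r_k:=\theta^kr_0$. We construct nested intervals $[a_k,b_k]$ of length $2A(1-\eta)^k$ that contain the values of $q/p$ in $G\cap B_{r_k}(z_0)$. This implies the lemma. For $k=0$ we take $[-A,A]$.

Assume that the intervals are constructed up to the index $k$, and put $r:=r_{k+1}$. The functions $(q-a_kp)/(b_k-a_k)$ and $(b_kp-q)/(b_k-a_k)$ add up to $p$. So one of them, which we call $\xi$, satisfies $\int_{B^r}\xi\ge\frac12\int_{B^r}p$. It suffices to prove that $\xi\ge\eta p$ in $B_r(z_0)$.

We know that $\xi\ge0$ in $B_{r_k}(z_0)$, that $|\xi|\le2^{k-i}p$ in $B_{r_i}(z_0)$ for $i\le k$, and that $|\xi|$ and $|L\xi|$ are at most $C2^k$. If $\theta^\beta\le\frac14$, then~\eqref{BH2} yields
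\begin{equation}\label{BH4}
2^k+\int_{B_3\setminus B_{r_k}(z_0)}\frac{|\xi(y)|\,dy}{|y-z_0|^{n+2\sigma}}\le C2^k+C\sum_{i<k}2^{k-i}I(r_{i+1})\le C\theta^\beta I(r).
\end{equation}
Suppose that $\xi(z_1)<\eta p(z_1)$ for some $z_1\in B_r(z_0)$. Let $\phi$ be a cutoff at scale $r$ with $\phi(z_1)=0$ and $\phi=1$ outside $B_r(z_1)$, and set
$$\Xi:=\xi-\eta p+\eta\,\phi\sup_{B_{3r}(z_0)}p.$$
This function has a negative minimum in $B_{3r}(z_0)$ at some $z\in G\cap B_{2r}(z_0)$. By~\eqref{BH1}, the ball $B^r$ contributes at least $cI(r)$ to $L\Xi(z)$. The rest of $B_{3r}(z_0)$ gives a nonnegative contribution. By~\eqref{BH4}, the complement contributes at least $-C(\theta^\beta+\eta)I(r)$. On the other hand, \eqref{PQ}, \eqref{BH3} and~\eqref{BH4} give $L\Xi(z)\le C(\theta^\beta+\eta)I(r)$. For $\theta$ and $\eta$ small, this is a contradiction.
\end{proof}

\subsection{Detachment from the wall}

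\begin{proof}[Proof of Proposition~\ref{STEEP}]
By~\eqref{INV}, \eqref{UINV} and Lemmas~\ref{CONE} and~\ref{BH}, the functions $x'\mapsto u(x',\varphi(x')+t)$ are bounded in $C^{1,\gamma}$ and converge to $g$ as $t\searrow0$. So $g\in C^{1,\gamma}$. We claim that
\begin{equation}\label{HOPF}
p(z)\approx\big(z_n-g(z')\big)^\sigma\qquad\text{if }|z'|<\tfrac a2\text{ and }g(z')<z_n<\tfrac12.
\end{equation}
The upper bound holds because $p\in C^\sigma$ vanishes on the graph of $g$.

For the lower bound, fix $z_0$ on this graph with $|z_0'|<a/2$, and let
$$f(z):=z_n-g(z_0')-\nabla g(z_0')\cdot(z'-z_0')-N|z-z_0|^{1+\gamma}.$$
For a large constant $N$, the set $\{f>0\}$ is contained in $G\cap B_{a/2}(z_0)$. Since $f$ is concave, $|\nabla f|\approx1$ where $f$ is positive and small. Fix a small $\e<\gamma\sigma$ and put $\Psi:=f_+^\sigma+f_+^{\sigma+\e}$. By~\eqref{KZ}, freezing the kernel of $L$ at $z$ changes $L\Psi(z)$ by at most $C(1+|\log f(z)|)$. So Lemma~\ref{POW} gives
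$$L\Psi\ge cf^{\e-\sigma}-Cf^{\gamma\sigma-\sigma}-C(1+|\log f|)$$
where $f$ is positive and small. Hence $L\Psi\ge-C$ throughout $\{f>0\}$.

If $p-t\Psi$ had a negative minimum, \eqref{PQ} would give $-Ct\le Lp\le Ct-c$ at the minimum point. Therefore $p\ge t\Psi$ for a small constant $t$. This proves~\eqref{HOPF} near the graph of $g$, and Lemma~\ref{LOW} proves it elsewhere.

Integrating~\eqref{HOPF}, we find $\Phi\approx(z_n-g)^{1+\sigma}$. Then~\eqref{INV} and~\eqref{UINV} give $\partial_nu\approx d^{-\frac\sigma{1+\sigma}}$ for $|x'|<a/2$ and $0<d<c_2$. In this region the graph of $u$ lies in $\BB(\bar x)$, the tangential derivatives are bounded, and so $u$ is H\"older continuous. Lemma~\ref{BH} now shows that $\tau\cdot\nabla u$ is H\"older continuous in $x$. We choose $c_*$ so that this region contains $U$ for all small $\e_*$, we rename $\gamma$, and we scale back.
\end{proof}

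\section{A maximum principle up to the wall and proof of Theorem~\ref{T1}}

\subsection{Regularity at the natural scale}
From now on we regard the jump as a function of $x'$, and we set
$$\rho(x):=d(x)+|j(x')|.$$

\begin{lemma}\label{STRUCT}
In $B_6$, the function $u|_\Omega$ is continuous up to the boundary and $j$ is Lipschitz. For $x\in\Omega\cap B_6$, the surface $\Sigma$ is regular at $X$ at scale $cD(x)$, and
\begin{equation}\label{GRAD}
D\approx\rho,\qquad|\tau\cdot\nabla u|\le C,\qquad|\nabla u|\le C\Big(\frac\rho d\Big)^{\frac\sigma{1+\sigma}}.
\end{equation}
Moreover,
\begin{gather}
|\tau\cdot\nabla v(x)-\tau\cdot\nabla v(y)|\le C\Big(\frac{|x-y|}{\rho(x)}\Big)^\gamma\quad\text{for }y\in\Omega\cap B_{c\rho(x)}(x),\label{HOL}\\
|\nabla^ku(x)|\le C_k\,d(x)^{1-k}\quad\text{for }k\ge1,\text{ if }d(x)\ge|j(x')|.\label{HIGH}
\end{gather}
In the flat case, the same holds in the whole halfspace.
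\end{lemma}

\begin{proof}
If $v$ does not tend to zero at a boundary point, then this point belongs to $\overline U$ for some steep point as in Proposition~\ref{STEEP}. So $v$ has a finite limit at every boundary point.

If $x$ is steep, then $|j(x')|\ge D(x)/2$ and $|j(x')|\le2D(x)$, and the estimates follow from Proposition~\ref{STEEP}.

Suppose that $x$ is not steep, so that $|v(x)|\le d(x)/\e_*$. Let $y\in\Omega\cap B_7$ satisfy $|x-y|\le2d(x)$ and $|v(y)|\ge Md(x)$. If $M$ is a large constant, then $y$ is steep and $|x-y|<c_*D(y)$. Proposition~\ref{STEEP} at $y$ gives $|v(x)|\ge|v(y)|/2$, which is impossible for $M$ large. Therefore $|v|\le Cd(x)$ in $B_{2d(x)}(x)\cap B_7$. In particular $|j(x')|\le Cd(x)$, and the estimates follow from (R1).

The bound on $\tau\cdot\nabla u$ shows that $j$ is Lipschitz.
\end{proof}

In particular $u\in BV(B_6)$. Over $B_6$, the surface $\Sigma$ consists of the graph of $u$ and of a vertical part, of height $|j|$, contained in the wall.

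\subsection{The linearized operator}
For $x\in\Omega\cap B_3$, we define
$$\LL f(x):=\pv\int_{\R^n}\big(f(y)-f(x)\big)\,K(X-Y)\,dy.$$
On the graph $dy=\nu_{n+1}\,d\HH^n$, and $\nu_{n+1}=0$ on the wall. So~\eqref{CANC}, with $r=cD(x)$ and $V=(f(y)-f(x))e_{n+1}$, gives
\begin{equation}\label{L1}
|\LL f(x)|\le Cr^{-s}\big(|\nabla f(x)|+r\|\nabla^2f\|_{L^\infty(B_r(x))}\big)+C\int_{\R^n}\frac{|f(y)-f(x)|}{(r+|x-y|)^{n+2\sigma}}\,dy.
\end{equation}
In particular, $|\LL f|\le CD^{-s}\|f\|_{C^{1,1}(\R^n)}$. For $y\in B_8\setminus\Omega$ we have $|X-Y|\approx D(x)+|x-y|$. Hence
\begin{equation}\label{KILL}
\int_{B_{CD(x)}(x)\cap B_8\setminus\Omega}K(X-Y)\,dy\ge cD(x)^{-2\sigma}.
\end{equation}

\begin{lemma}\label{EQW}
The function $w:=(\tau\cdot\nabla v)\,\chi_{\Omega\cap B_4}$ satisfies $|\LL w|\le CD^{-s}$ in $\Omega\cap B_3$.
\end{lemma}

\begin{proof}
We use~\eqref{DEQ} with $T:=(\tau(x),\tau\cdot\nabla u(x))$, which is bounded. We take $\zeta$ supported over $B_5$ and equal to $1$ on the part of $\Sigma$ over $B_4$. The volume term is bounded. Since $\tau$ is tangent to the wall,
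$$\pv\int_{\R^n}\big(\tau\cdot\nabla u(y)-\tau\cdot\nabla u(x)\big)K\zeta\,dy=\pv\int_\Sigma\big(\tau(x)-\tau(y),0\big)\cdot\nu\,K\zeta\,d\HH^n+O(1).$$
We split the last integral with a cutoff at scale $r=cD(x)$ around $X$. The inner part is $O(r^{-s})$ by~\eqref{CANC}. By the divergence theorem, the outer part is bounded by $C\int_{\R^{n+1}\setminus\BB_{r/2}}K\le Cr^{-s}$. It remains to subtract $\tau\cdot\nabla u_0$, which is of class $C^{1,1}$, and to use~\eqref{L1}.
\end{proof}

The next lemma applies equally to points near the wall and to points far from it. All functions to which we apply $\LL$ are locally integrable and grow at most like a power smaller than $2\sigma$.

\begin{lemma}\label{WH}
Let $f\ge0$ in $\R^n$, $\bar x\in\Omega\cap B_2$, and $t>f(\bar x)$. Suppose that, in $\{x\in\Omega:X\in\BB(\bar x)\}$, the function $\min\{f,t\}$ is continuous, and that $f$ is locally $C^{1,1}$ with $\LL f\le0$ wherever $f<t$. Then
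$$t\ge c\,D(\bar x)^{2\sigma}\int_{\{Y\notin\BB(\bar x)\}}f(y)\,K(\bar X-Y)\,dy.$$
\end{lemma}

\begin{proof}
Let $\bar x$ be steep. We use the coordinates of Section~\ref{S31} and regard $f$ as a function of $z\in G$. The Jacobian of the map $z\mapsto x$ is $p$. Put $\xi:=(f-t)p$ in $G$ and $\xi:=0$ elsewhere. Then $\xi\ge-t$, $\xi(0)<0$, and $\min\{\xi,0\}$ is continuous. So $\xi+t|z|^2$ has a negative minimum in $B_3$ at some $z\in G\cap B_1$. There $0\le f(z)<t$ and $L\xi(z)\ge-Ct$.

Let $x$ be the point corresponding to $z$. By~\eqref{PQ}, the part of $\LL f(x)$ that comes from $G\cap B_3$ is
$$\pv\int_{B_3}\big(f(y)-f(z)\big)p(y)k(z,y)\,dy=L\xi(z)-\big(f(z)-t\big)Lp(z)\ge-Ct.$$
The remaining points of the graph are at distance at least $1$ from $X$. They contribute at least
$$c\int_{\{Y\notin\BB(\bar x)\}}f(y)K(\bar X-Y)\,dy-Ct.$$
Since $\LL f(x)\le0$, the claim follows by scaling back. If $\bar x$ is not steep, the same argument works with $z=x$ and $p\equiv1$, in a ball of radius $cd(\bar x)$.
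\end{proof}

\begin{corollary}\label{MP}
Let $f$ be bounded above, with $f\le0$ outside $\Omega\cap B_2$ and $f_+$ continuous in $\Omega$. Suppose that $f$ is locally $C^{1,1}$ and $\LL f\ge0$ in $\{f>0\}$. Then $f\le0$. In the flat case, $B_2$ can be replaced with $\R^n$.
\end{corollary}

\begin{proof}
Suppose that $m:=\sup f>0$. For any $t\in(0,m)$, apply Lemma~\ref{WH} to $m-f$ at a point where $m-f<t$. Since $m-f\ge m$ outside $\Omega$, \eqref{KILL} gives $t\ge cm$. This is false for $t$ small.
\end{proof}

\subsection{Global regularity of the trace}
We fix a smooth function $\phi$ with $0\le\phi\le1$, $\phi=0$ in $B_1$, and $\phi=1$ outside $B_2$. It will be used to localize, and it satisfies $|\LL\phi|\le CD^{-s}$.

Supersolutions are produced by the following remark. Let $g>0$ in $\Omega$, $g=0$ outside $\Omega$, and $\theta\in(0,1)$. By the concavity of $t\mapsto t^\theta$,
$$\LL g^\theta(x)\le\theta g^{\theta-1}(x)\,\LL g(x)-(1-\theta)g^\theta(x)\int_{\Omega^c}K(X-Y)\,dy.$$
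Thus, by~\eqref{KILL}, for $\theta$ small depending on $C$,
\begin{equation}\label{SMALLP}
\LL g(x)\le Cg(x)D(x)^{-2\sigma}\quad\Longrightarrow\quad\LL g^\theta(x)\le-c\,g^\theta(x)D(x)^{-2\sigma}.
\end{equation}

\begin{lemma}\label{DEC}
There is $\vartheta\in(0,\frac14]$ such that $|w|\le C\rho^{\frac\vartheta{1+\vartheta}}$ in $\Omega\cap B_1$.
\end{lemma}

\begin{proof}
Extend $j$ to a bounded Lipschitz function on $\R^{n-1}$. Let $h\approx|d|+|j|$ be as in~\eqref{REG}, and let $g:=h\chi_\Omega$. By~\eqref{L1}, $\LL g\le\LL h\le CD^{-s}\le CgD^{-2\sigma}$. So~\eqref{SMALLP} gives $\LL g^\theta\le-cD^{\theta-2\sigma}\le-cD^{-s}$ for a small $\theta$. By Lemma~\ref{EQW}, Corollary~\ref{MP} applies to $\pm w-\|w\|_{L^\infty}\phi-Ag^\theta$ when $A$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
The gradient bound is~\eqref{GRAD}. It implies $|\nabla u|\le Cd^{-\frac\sigma{1+\sigma}}$, and hence H\"older continuity with exponent $\frac1{1+\sigma}=\frac2{3+s}$. Near a point with $j\ne0$, the two-sided bound on $\partial_nu$ in Proposition~\ref{STEEP} shows that this exponent is optimal.

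Let $x,y\in\Omega\cap B_1$. If $|x-y|\ge c\rho(x)^2$, then $\rho(x)+\rho(y)\le C|x-y|^{1/2}$, and we bound $|w(x)|+|w(y)|$ by Lemma~\ref{DEC}. Otherwise, \eqref{HOL} gives $|w(x)-w(y)|\le C|x-y|^{\gamma/2}$. So $w$ is H\"older continuous up to the boundary. After renaming $\gamma$, the functions $x'\mapsto v(x',\varphi(x')+t)$ are therefore bounded in $C^{1,\gamma}$, and so is their limit $j$.
\end{proof}

\section{The sharp size of the jump and proof of Theorem~\ref{T2}}

By Lemma~\ref{DEC}, $|\nabla j|\le C|j|^{\frac\vartheta{1+\vartheta}}$. Hence $|j|^{\frac1{1+\vartheta}}$ is Lipschitz, and we extend it to a bounded nonnegative Lipschitz function on $\R^{n-1}$. In this section,
$$h\approx|j|^{\frac1{1+\vartheta}}+|d|\quad\text{is as in~\eqref{REG}},\qquad\omega:=\frac{h^{1+\vartheta}}d\approx\frac{|j|}d+d^\vartheta\quad\text{in }\Omega.$$
The function $h^{1+\vartheta}$ has a bounded $C^{1,\vartheta}$ seminorm.

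\subsection{Flatness above the scale of the jump}

\begin{lemma}\label{FLAT}
There is $\e_1\in(0,\frac14]$ such that $|\nabla v|\le C\omega^{\e_1}$ in $B_1\cap\{d>|j|\}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{DEC}, only $\partial_nv$ needs to be considered. The function $w_n:=\partial_nv\,\chi_{B_4\cap\{d>|j|\}}$ is bounded, by~\eqref{GRAD}. Let $x\in\Omega\cap B_2$ satisfy $d(x)\ge2|j(x')|$, so that $D(x)\approx d(x)$.

We use~\eqref{DEQ} with $T=(e_n,\partial_nu(x))$, as in Lemma~\ref{EQW}. There are two new terms, one from the wall and one from the layer $\{0<d\le|j|\}$. On each line $\{y'=\text{const}\}$, the jump and the integral of $|\partial_nv|$ over the layer are at most $C|j(y')|$, by~\eqref{GRAD}. For $y$ in the closed layer, $|x-y|\ge c(d(x)+|x'-y'|)$, because $j$ is Lipschitz. Also, $|j(y')|\le C(|j(x')|+|x'-y'|^{1+\vartheta})$. Therefore
$$|\LL w_n(x)|\le Cd^{-s}+C\int_{\R^{n-1}}\frac{|j(x')|+|y'|^{1+\vartheta}}{(d+|y'|)^{n+2\sigma}}\,dy'\le C\omega\,d^{-2\sigma}.$$

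Now let $g:=\omega^{1/2}\chi_\Omega$. Since $h\ge cd$, for $y\in\Omega$ we have
$$\frac{g(y)}{g(x)}\le C\Big(1+\frac{|x-y|}{d(x)}\Big)^{\frac{1+\vartheta}2}\Big(\frac{d(x)}{d(y)}\Big)^{\frac12},$$
and $|\nabla^kg|\le Cg(x)d(x)^{-k}$ in $B_{cd(x)}(x)$ for $k=1,2$. By~\eqref{L1} and~\eqref{SMALLP}, $\LL g^{2\e_1}(x)\le-c\,\omega^{\e_1}d^{-2\sigma}$ for $\e_1$ small.

Consider $f:=\pm w_n-\|w_n\|_{L^\infty}\phi-Ag^{2\e_1}$. For $A$ large, $f$ can be positive only at points of $\Omega\cap B_2$ where $\omega$ is small. At these points $d\ge2|j|$ and $d^{-s}\le C\omega d^{-2\sigma}$, so $\LL f\ge0$. Corollary~\ref{MP} gives the result.
\end{proof}

Integrating in the direction $e_n$, we obtain
\begin{equation}\label{VB}
|v|\le C|j|^{\e_1}\rho^{1-\e_1}+C\rho^{1+\vartheta\e_1}.
\end{equation}
Let $x\in\Omega\cap B_2$ be a point where $\omega$ is small. Then
$$|v(y)-v(x)|\le C|x-y|\big(\omega(x)+|x-y|^\vartheta\big)^{\e_1}\qquad\text{for }y\in B_5.$$
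This follows from Lemma~\ref{FLAT} when $|x-y|\le cd(x)$, and from~\eqref{VB} otherwise. Hence, with $k_x(y):=K(y,\nabla u_0(x)\cdot y)$, for all $y\in\R^n$
\begin{equation}\label{KX}
|K(X-Y)-k_x(y-x)|\le C\big(\omega(x)+|x-y|^\vartheta\big)^{\e_1}|x-y|^{-n-2\sigma}.
\end{equation}

\subsection{Barriers on an enlarged domain}

\begin{lemma}\label{BAR}
There are $r_1>0$ and bounded functions $\Psi_\pm$ with the following properties. They vanish outside $\Omega\cap B_3$, are continuous in $\Omega\cap B_3$, and are locally $C^{1,1}$ there when $\rho<r_1$. They satisfy
$$\LL\Psi_+\le-D^{-s}\quad\text{and}\quad\LL\Psi_-\ge D^{-s}\qquad\text{in }\Omega\cap B_2\cap\{\rho<r_1\}.$$
In $\Omega\cap B_3$ we have $\Psi_+\approx\rho^\sigma$ and $\Psi_-\le C\rho^\sigma$. Finally, $\Psi_-\ge c\rho^\sigma$ at the points of $\Omega\cap B_3$ where $C|j|\le d\le c$.
\end{lemma}

\begin{proof}
Fix $\e:=\min\{\e_1(1-s),\frac1{20}\}$. We will choose, in this order, $A$ large, $\delta$ small, $M\ge1/\delta$ large, and $r_1$ small. Until the last paragraph, constants do not depend on $\delta$ or $M$ unless indicated. Define
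$$\mu:=Mh^{1+\vartheta},\qquad\hd:=d+\mu,$$
$$F_0:=\hd_+^{\,\sigma},\qquad F_1:=\mu^\e\,\hd_+^{\,\sigma-\e},\qquad F_2:=M^\e\,\hd_+^{\,\sigma+\vartheta\e}.$$
Let $x\in\Omega\cap B_2$ with $\rho(x)<r_1$. For $r_1$ small, $Mh^\vartheta$ is as small as we wish at $x$. Hence, at $x$, we have $|\nabla\hd|\approx1$ and $\hd\le Ch$. With $\lambda:=\mu/\hd\in(0,1)$, we also have at $x$
\begin{equation}\label{RAT}
F_1=\lambda^\e F_0,\qquad F_2=(\hd/h)^{(1+\vartheta)\e}F_1=(M\hd^{\,\vartheta})^\e F_0,\qquad M\hd^{\,\vartheta}\le C\lambda.
\end{equation}
The rescaled functions $y\mapsto F_i(x+\hd(x)y)/F_i(x)$ are bounded in $C^{1,1}(B_c)$, and they are at most $C(1+|y|)^{(1+\vartheta)(\sigma+\e)}$ in $\R^n$. This exponent stays below $2\sigma$ even after adding $\vartheta\e_1$. We first estimate $\LL$ on
$$\Psi^0_\pm:=F_0\pm2(F_1-AF_2).$$

\smallskip
\emph{Step 1: the points with $d\ge\delta\hd$.} Here $\omega\le\lambda/(M\delta)$ is small. We compare $\LL$ with the operator $L_{k_x}$. By~\eqref{HIGH} and the cancellation of odd terms, the ball of radius $\omega^{\e_1}d$ around $x$ contributes at most $C\omega^{\e_1(1-s)}F_id^{-2\sigma}$ to each operator. Outside this ball we use~\eqref{KX} and $d^\vartheta\le C\omega$. We get
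\begin{equation}\label{FRZ}
|\LL F_i-L_{k_x}F_i|\le C_\delta\,\omega^{\e_1(1-s)}F_i\,\hd^{-2\sigma}\le C_\delta M^{-\e}\lambda^\e F_i\,\hd^{-2\sigma}.
\end{equation}
Next we apply Lemma~\ref{POW} to $\hd$, with $N=CM$. Together with~\eqref{RAT}, it gives at $x$
\begin{gather*}
|L_{k_x}F_0|\le C(M\hd^{\,\vartheta})^{\sigma-\e}F_1\hd^{-2\sigma},\qquad L_{k_x}F_2\ge cF_2\hd^{-2\sigma},\\
\mu(x)^\e L_{k_x}\hd_+^{\,\sigma-\e}\le-cF_1\hd^{-2\sigma}.
\end{gather*}
It remains to account for the variation of $\mu^\e$. Let $\e':=(1+\vartheta)\e$. The function $y\mapsto\mu^\e(x+\hd y)/\mu^\e(x)-1$ has $C^{1,1}(B_c)$ norm at most $C\hd/h$, and it is bounded by $C(\hd|y|/h)^{\e'}$ in $\R^n$. So this variation contributes at most $C(\hd/h)^{\e'}F_1\hd^{-2\sigma}=CF_2\hd^{-2\sigma}$, and
$$L_{k_x}F_1\le(-cF_1+CF_2)\hd^{-2\sigma}.$$
We fix $A$ so that $L_{k_x}(F_1-AF_2)\le-cF_1\hd^{-2\sigma}$. For any given $\delta$, if $M$ is large and then $r_1$ is small, the term $L_{k_x}F_0$ and the errors in~\eqref{FRZ} are absorbed. Thus
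\begin{equation}\label{ST1}
\pm\LL\Psi^0_\pm(x)\le-cF_1\hd^{-2\sigma}\le-c\,\hd^{\,\vartheta\e-\sigma}.
\end{equation}

\smallskip
\emph{Step 2: the points with $d<\delta\hd$.} Here $|j|\le C\mu/M\le C\delta\hd$, so $D\le C\delta\hd$. By~\eqref{L1},
\begin{equation}\label{ST2}
|\LL\Psi^0_\pm(x)|\le C\hd^{\,\sigma-1}D^{-s}\le C\delta\,\hd^{\,\sigma}D^{-2\sigma}.
\end{equation}

\smallskip
\emph{Step 3: truncation.} Let $\Psi^1_\pm$ be defined as $\Psi_\pm^0$, with $\min\{AF_2,F_0/8\}$ in place of $AF_2$, and put $\Psi_\pm:=\Psi^1_\pm\chi_{\Omega\cap B_3}$. For $r_1$ small, the minimum and the restriction to $B_3$ act only at distance at least $c_M$ from $x$. So they change $\LL$ at $x$ by at most $C_M$.

Outside $\Omega$ we have $\hd\le\mu$, so $F_1\ge F_0$ and $\pm\Psi_\pm^1\ge\frac34F_0$. Hence the restriction to $\Omega$ can only improve~\eqref{ST1}. At the points of Step~2, by~\eqref{KILL}, it lowers $\pm\LL\Psi^1_\pm$ by at least $c\hd^{\,\sigma}D^{-2\sigma}$. This dominates~\eqref{ST2} once $\delta$ is fixed small. In both cases,
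$$\pm\LL\Psi_\pm(x)\le-c\,\hd^{\,\vartheta\e-\sigma}+C_M.$$

Now $M$ is fixed, and $\hd\approx\rho\approx D$ in $\Omega\cap B_3$. Since $\sigma-\vartheta\e>s$, the differential inequalities follow for $r_1$ small. In $\Omega\cap B_3$ we have $\frac34F_0\le\Psi_+\le3F_0$ and $(1-2\lambda^\e)F_0\le\Psi_-\le\frac54F_0$. Since $\lambda\le M\omega$, the remaining bounds follow.
\end{proof}

\begin{lemma}\label{COMP}
Let $W$ be bounded, zero outside $\Omega\cap B_4$, and locally $C^{1,1}$ in $\Omega\cap B_4$. Suppose that, for some $\delta\ge0$,
$$W\ge-\delta\ \text{ in }\R^n,\qquad\LL W\le\delta D^{-s}\ \text{ in }\Omega\cap B_2.$$
\begin{itemize}
\item[(a)] We have $W\ge-C\delta\rho^\sigma$ in $\Omega\cap B_1$.
\item[(b)] There are constants $r_2,\delta_2>0$ such that the following holds. If $\delta\le\delta_2$, $|j|\le r_2$ in $B_4$, and $W\ge1$ in $B_3\cap\{d\ge r_2\}$, then $W\ge c\rho^\sigma$ in $\Omega\cap B_{1/4}$.
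\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $f:=W+\delta\phi+A\delta\Psi_+$. For $A$ large, $f\ge0$ outside $\Omega\cap B_2\cap\{\rho<r_1\}$, and $\LL f\le0$ in this set. By Corollary~\ref{MP}, $f\ge0$ everywhere.

(b) Fix $t>0$ with $t\Psi_-\le1$, and $t'>0$ with $t'|\LL\phi|\le\frac t2D^{-s}$. Choose $r_2$ and $\delta_2$ so small that $2r_2<r_1$, $\delta_2\le t/2$, and $t\Psi_-+\delta_2\le t'$ wherever $\rho\le2r_2$. Then $t\Psi_--W-t'\phi$ can be positive only in $\Omega\cap B_2\cap\{d<r_2\}$, where it is a subsolution. By Corollary~\ref{MP}, $W\ge t\Psi_-$ in $B_1$. Hence, for $r_2$ small,
\begin{equation}\label{WLOW}
W\ge c\rho^\sigma\quad\text{in }\Omega\cap B_1\cap\{d\ge C_2|j|\},
\end{equation}
where $c$ and $C_2$ do not depend on $r_2$ or $\delta_2$.

Now let $\bar x\in\Omega\cap B_{1/4}$ with $d(\bar x)<C_2|j(\bar x')|$. Let $\mathcal B$ be the ball of radius $|j(\bar x')|$ centered at $\bar x+C_3|j(\bar x')|e_n$. If $C_3$ is large and $r_2$ is small, then~\eqref{WLOW} holds in $\mathcal B$, the graph over $\mathcal B$ avoids $\BB(\bar x)$, and $\rho<r_1$ on the graph inside $\BB(\bar x)$. Lemma~\ref{WH}, applied to the function $f$ of part~(a), gives $f(\bar x)\ge c\rho(\bar x)^\sigma$. Thus $W(\bar x)\ge(c-C\delta)\rho(\bar x)^\sigma$, and we reduce $\delta_2$ if necessary.
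\end{proof}

Applying part~(a) to $\pm w$, we reach the sharp estimate
\begin{equation}\label{SHARP}
|\tau\cdot\nabla v|\le C\rho^\sigma.
\end{equation}
On the boundary it reads $|\nabla j|\le C|j|^\sigma$. Since $1-\sigma=\frac{1-s}2$, this proves that $\kappa$ is Lipschitz.

\subsection{Expansion at continuity points}\label{S53}
Suppose that $j(0)=0$. After a horizontal rotation and a vertical translation, $\nabla\varphi(0)=0$ and $u_0(0)=0$. We set $\ell(x):=\nabla u_0(0)\cdot x$ and $U:=u-\ell$. Since $\kappa$ is Lipschitz, $|j(x')|\le C|x'|^2$. By~\eqref{VB}, the bound
\begin{equation}\label{BETA}
|U(x)|\le C|x|^\beta\quad\text{in }B_1
\end{equation}
holds with $\beta=\beta_0:=1+\vartheta\e_1$. The next lemma improves the exponent, with $\alpha$ as in (R3).

\begin{lemma}\label{IMP}
There is a constant $\theta>0$ with the following property. If~\eqref{BETA} holds for some $\beta\in[\beta_0,1+\sigma]$, then for every small $r$ there is $b_r\in\R^n$ such that
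$$\big|U(x)-(x_n)_+^\sigma\,b_r\cdot x\big|\le Cr^{\beta'}\quad\text{in }B_r,\qquad\text{where }\ \beta':=\frac{\beta+\theta(1+\sigma+\alpha)}{1+\theta}.$$
\end{lemma}

\begin{proof}
For $R$ small, let
$$V(x):=R^{-\beta}U(Rx),\qquad\eta:=R^{\beta-1},\qquad\delta:=R^{\theta_0},\qquad\theta_0:=\min\Big\{1-\sigma,\frac{\beta_0-1}8\Big\}.$$
Then $|V(x)|\le C|x|^\beta$ in $B_{1/R}$. By~\eqref{SHARP}, for $x\in\Omega$ near the origin,
$$|v(x)|\le|v(d(x)e_n)|+C|x'|\big(d(x)+|x'|^2\big)^\sigma.$$
Since $R^{2-\beta}\le\delta$, this gives
\begin{equation}\label{STRIP}
|V|\le C\delta^\sigma\quad\text{in }B_2\cap\{x_n\le2\delta\}.
\end{equation}
In $B_2\cap\{x_n>\delta/2\}$, \eqref{HIGH} gives $|\nabla^8V|\le C\eta^{-1}\delta^{-7}$. Let $H:=B_1\cap\{x_n>\delta\}$. Interpolating with $|V|\le C$, we find that
\begin{equation}\label{INTP}
\delta|\nabla V|+\delta^2|\nabla^2V|\le C\eta^{-1/4}\quad\text{within distance $\delta/4$ of }H.
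\end{equation}

Put $\mathcal K(z,t):=K(z,\ell(z)+\eta t)$ and $k(z):=\mathcal K(z,0)$. Then
$$|\mathcal K(z,t)-k(z)|\le C\min\{\eta|t|/|z|,1\}\,|z|^{-n-2\sigma}.$$
For $x\in H$, equation~\eqref{EQ} becomes
$$\pv\int_{\R^n}\int_0^{V(y)-V(x)}\mathcal K(y-x,t)\,dt\,dy=0.$$
For $y\in B_2$ we replace $\mathcal K$ with $k$. The region $|x-y|\ge\delta/4$ gives an error of at most $C\eta\delta^{-3}$. In the region $|x-y|<\delta/4$ we pair $y$ with $2x-y$ and use that $\mathcal K$ is even. By~\eqref{INTP}, the error is at most
$$C\eta\,\|\nabla V\|_{L^\infty}\|\nabla^2V\|_{L^\infty}\int_{B_\delta}|z|^{2-n-2\sigma}\,dz\le C\eta^{1/2}\delta^{-3},$$
where the norms are taken in $B_{\delta/4}(x)$. The points $y\notin B_2$ contribute
$$P(x)-V(x)\int_{B_2^c}k(y-x)\,dy+O(\eta),\qquad P(x):=\int_{B_2^c}\int_0^{V(y)}\mathcal K(y-x,t)\,dt\,dy.$$
Here we used the growth of $V$ in $B_{1/R}$ and the inequality $R^{2\sigma}\le\eta$. For the same reasons,
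$$|\nabla P(x)|\le C\int_{B_2^c}\frac{\min\{|V(y)|,|y|/\eta\}}{|y|^{n+2\sigma+1}}\,dy\le C.$$
As $\eta^{1/2}\delta^{-3}\le\delta$, we have proved that
\begin{equation}\label{LIN}
|L_k(V\chi_{B_2})+P|\le C\delta\quad\text{in }H.
\end{equation}
Touching the bounded function $V\chi_{B_2}$ from above and from below inside $B_{1/4}(e_n/2)$, we also see that $|P|\le C$.

Let $\phi_0$ be a smooth cutoff, equal to $1$ in $(-\infty,1]$ and to $0$ in $[2,+\infty)$. Let $V_1$ solve
$$L_kV_1=L_k(V\chi_{B_2})+P\ \text{ in }H,\qquad V_1=V\chi_{B_2}\,\phi_0(x_n/\delta)\ \text{ outside }H.$$
By~\eqref{STRIP}, \eqref{LIN} and the maximum principle, $|V_1|\le C\delta^\sigma$. The function $V\chi_{B_2}-V_1$ vanishes in $\{x_n\le\delta\}$ and has right-hand side $-P$, so (R3) applies to it. We obtain $a\in\R$ and $b\in\R^n$, both bounded by $C$, such that
$$\big|V(x)-(x_n)_+^\sigma(a+b\cdot x)\big|\le C\big(|x|^{1+\sigma+\alpha}+\delta^\sigma\big)\quad\text{in }B_{1/8}.$$
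Evaluating at $x=\delta^\sigma e_n$ and using~\eqref{BETA}, we get $|a|\le C\delta^{\sigma(1-\sigma)}$. So, with $t:=\delta^{\sigma(1-\sigma)/3}$,
$$\big|V(x)-(x_n)_+^\sigma\,b\cdot x\big|\le Ct^{1+\sigma+\alpha}\quad\text{in }B_t.$$
We have $t=R^\theta$, with $\theta$ independent of $\beta$. Scaling back, we obtain the claim for $r=R^{1+\theta}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
The Lipschitz bound on $\kappa$ follows from~\eqref{SHARP}.

In Lemma~\ref{IMP}, we have $|b_r-b_{r/2}|\le Cr^{\beta'-1-\sigma}$. If $\beta'\le1+\sigma$, summing over dyadic scales shows that~\eqref{BETA} holds with every exponent smaller than $\beta'$. Since $\beta'-\beta\ge\theta\alpha/(1+\theta)$, after a bounded number of steps we reach $\beta'>1+\sigma$. Then $b_r$ converges to some $b$, and for a small $\gamma>0$
\begin{equation}\label{EXP0}
F(x):=U(x)-(x_n)_+^\sigma\,b\cdot x=O(|x|^{1+\sigma+\gamma}).
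\end{equation}
This gives~\eqref{EXP}, because $u_0-\ell$ and $\dist(x,\Omega^c)-(x_n)_+$ are $O(|x|^2)$.

By~\eqref{HIGH}, $|\nabla^kF|\le C_k|x|^{1-k}$ near the origin in every cone $\{x_n\ge c|x|\}$. Interpolating with~\eqref{EXP0} for $k$ large, we find that in every such cone
\begin{equation}\label{EXP1}
|\nabla F|+|x|\,|\nabla^2F|\le C|x|^{\sigma+\gamma/2}.
\end{equation}
By~\eqref{EXP0} and~\eqref{EXP1}, for $x=te_n$ with $t$ small and for $y\in B_1$,
$$|u(y)-u(x)-\nabla u(x)\cdot(y-x)|\le C|y-x|^{1+\sigma}.$$
Since $\sigma>s$, we can let $t\searrow0$ in~\eqref{EQ}, written with the linear function $z\mapsto\nabla u(x)\cdot z$, by dominated convergence. So the curvature vanishes at the origin. At a point of the trace with $j\ne0$, the surface $\Sigma$ is locally $C^{1,\sigma}$. Its curvature is then continuous, and it vanishes there too.
\end{proof}

\section{The edge of the sticky region and proof of Theorem~\ref{T3}}

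\subsection{The alternative at a continuity point}

\begin{proof}[Proof of Theorem~\ref{T3}]
We normalize as in Section~\ref{S53}, with $x_0=0$, and write $b(0)=(b',b_n)$. By~\eqref{EXP}, the graphs $u(r\,\cdot)/r$ satisfy (H) with the same $\Lambda$ for small $r$. We denote by $\LL_r$, $D_r$, $\rho_r$ the corresponding objects. Given a unit vector $e\in\R^{n-1}$, let $W_r(x):=r^{-\sigma}w(rx)$. By Lemma~\ref{EQW},
$$|\LL_rW_r|\le Cr^{\sigma-s}D_r^{-s}.$$
By~\eqref{SHARP}, $|W_r(x)|\le C(x_n+Cr|x|^2)_+^\sigma$ and $|W_r(x)|\le C|x|^\sigma$. Together with~\eqref{EXP1}, this shows that
\begin{equation}\label{BLOW}
W_r\to(b'\cdot e)\,(x_n)_+^\sigma\qquad\text{as }r\to0,
\end{equation}
locally uniformly in $\R^n$ and in $L^1\big((1+|x|)^{-n-2\sigma}dx\big)$. If $b'\cdot e\ge0$, the negative part of $W_r$ therefore has a vanishing tail. So $W_r\chi_{B_4}$ satisfies the hypotheses of Lemma~\ref{COMP} for the rescaled graph, with $\delta=o(1)$.

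Suppose that $b'=0$. Part~(a) of that lemma, applied for $\pm e$, gives $|W_r|\le o(1)\rho_r^\sigma$ in $B_1$. That is, $|\nabla\kappa|\le o(1)$ in $\{j\ne0\}\cap B_r$. Hence $\kappa(x')=o(|x'|)$, which is~(ii).

Suppose now that $b'\ne0$, and take $e:=b'/|b'|$. For small $r$, part~(b) applies to a fixed multiple of $W_r\chi_{B_4}$. Thus, in a neighborhood of the origin and for some $c_0>0$,
\begin{equation}\label{MON}
\partial_e\kappa\ge c_0\quad\text{wherever }\kappa\ne0.
\end{equation}

Next, let $x_1,x_2\in Z$ and $r:=|x_1-x_2|$. Subtracting the expansions~\eqref{EXP} at these two points, we see that the affine function $b(x_1)\cdot(x-x_1)-b(x_2)\cdot(x-x_2)$ is $O(r^{1+\gamma})$ in a ball of radius $cr$ contained in $B_{2r}(x_1)$. Therefore
\begin{equation}\label{WHIT}
|b(x_1)-b(x_2)|\le Cr^\gamma,\qquad|b(x_1)\cdot(x_2-x_1)|\le Cr^{1+\gamma}.
\end{equation}
In particular, near the origin, each line of $\R^{n-1}$ parallel to $e$ contains at most one zero of $\kappa$. By~\eqref{MON}, $\kappa$ increases along these lines at rate at least $c_0$. It changes sign on the line through the origin, and hence on all nearby lines.

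So $Z$ is locally a graph in the direction $e$, and this graph is Lipschitz because $\kappa$ is. By~\eqref{WHIT}, it is differentiable at each of its points $x_1$, with tangent space orthogonal to $b(x_1)$, and this space depends on $x_1$ in a $C^\gamma$ way. Finally, \eqref{MON} and the Lipschitz bound show that $|\kappa|$ is comparable to $\dist(\cdot,Z)$. This proves~(i).
\end{proof}

\subsection{An example}
We show that case~(i) occurs, using an odd datum in the spirit of the picture proposed in~\cite{DSV20b}. Let $\Omega:=(-9,9)^{n-1}\times(0,9)$. Outside $\Omega$, prescribe $u=\sign x_1$ in $\{x_n>0\}$ and $u=0$ in $\{x_n\le0\}$. Near the origin (H) holds, with $\varphi=0$ and $u_0=0$.

By (R4), $|u|\le1$ and $u$ is odd in $x_1$, so $j(0)=0$. Comparing $u$ with $u(\cdot+te_1)$ in $\Omega\cap(\Omega-te_1)$, we see that $u$ is nondecreasing in $x_1$. So $\partial_1\chi_E$ is a nonnegative measure, and it has mass outside $B_5\times\R$.

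Take $e=e_1$, so that $w\ge0$. Then~\eqref{DEQ} and~\eqref{VERT}, with $T=(e_1,w(x))$, give $\LL w<0$ in $\Omega\cap B_3$. In particular $w>0$ there. For a small fixed $r$, Lemma~\ref{COMP}(b) applies, with $\delta=0$, to a multiple of $w(r\,\cdot)\chi_{B_4}$. Hence $w\ge c_0\,x_n^\sigma$ near the origin for some $c_0>0$, and~\eqref{BLOW} shows that $b'\cdot e_1>0$.

\section{Graphs over a halfspace and proof of Theorem~\ref{T4}}

Throughout this section we are in the flat case, and we may assume that $\ell$ is linear.

\subsection{One-dimensional symmetry}
For $i<n$, the function $\partial_iv\,\chi_\Omega$ is bounded, by Lemma~\ref{STRUCT}. We use~\eqref{DEQ} with $T=(e_i,\partial_iu(x))$ and let $\zeta$ increase to $1$. The wall does not contribute, and we get $\LL(\partial_iv\,\chi_\Omega)=0$. By Corollary~\ref{MP}, $\partial_iv=0$. So $v=v(x_n)$, and $j$ is a finite constant.

The same computation in the direction $e_n$ gives
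$$\LL(v'\chi_\Omega)(x)=-\sign(j)\int_{\Sigma\cap\{y_n=0\}}K(X-Y)\,d\HH^n_Y.$$
If $j=0$, then $v'$ is bounded, by~\eqref{GRAD}, and Corollary~\ref{MP} gives $v\equiv0$.

By symmetry, it remains to consider $j>0$. Then $-v'$ is bounded above, since $\partial_nu>0$ at steep points and $\nabla u$ is bounded at the others. It is also a subsolution, so $v'\ge0$. Finally, we apply Lemma~\ref{FLAT} to $u(R\,\cdot)/R$, which satisfies (H) uniformly for $R\ge j$, and let $R\to+\infty$. We obtain
\begin{equation}\label{VP}
0\le v'(t)\le C(j/t)^{\e_1}\qquad\text{for }t>j.
\end{equation}

\subsection{Behavior at infinity}
Define
$$\mathsf K(t,r):=\int_{\R^{n-1}}K\big(y',t,\ell(y',t)+r\big)\,dy'.$$
This kernel is even and homogeneous of degree $-1-2\sigma$, and it is smooth and positive away from the origin of $\R^2$.

\begin{lemma}\label{RV}
As $R\to+\infty$, the functions $V_R(t):=v(Rt)/v(R)$ converge to $t_+^\sigma$ locally uniformly and in $L^1\big((1+|t|)^{-1-2\sigma}dt\big)$.
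\end{lemma}

\begin{proof}
By~\eqref{EQ}, $\mathcal A_RV_R=0$ in $(0,+\infty)$, where
\begin{gather*}
\mathcal A_Rf(t):=\pv\int_\R\frac{f(t')-f(t)}{|t'-t|^{1+2\sigma}}\,a_R(t,t')\,dt',\\
a_R(t,t'):=\int_0^1\mathsf K\Big(1,\theta\,\frac{v(Rt')-v(Rt)}{Rt'-Rt}\Big)\,d\theta.
\end{gather*}
The coefficient $a_R$ is symmetric. Let $t$ range in a compact subset of $(0,+\infty)$. By~\eqref{VP}, $a_R\to\mathsf K(1,0)$ uniformly in $t'$. By~\eqref{HIGH}, $a_R$ is uniformly Lipschitz near the diagonal. So, for $f\in C_c^\infty((0,+\infty))$,
$$\int_\R V_R\,\mathcal A_Rf=0,\qquad\mathcal A_Rf=-c_0(-\Delta)^\sigma f+o(1)(1+|t|)^{-1-2\sigma},$$
with $c_0>0$. We have $0\le V_R\le1$ in $(-\infty,1]$. Taking $f\ge0$ supported in $(\frac14,\frac34)$, we deduce that $\int_1^\infty V_R\,t^{-1-2\sigma}\,dt\le C$.

The functions $V_R$ are monotone. Along a subsequence they converge almost everywhere to a monotone function $V\ge0$, and the limit
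$$m:=\lim_{T\to+\infty}\lim_{R\to+\infty}\int_T^\infty V_R\,t^{-1-2\sigma}\,dt\ge0$$
exists. Passing to the limit, $(-\Delta)^\sigma V$ is a positive multiple of $m$ in $(0,+\infty)$. Comparison in $(0,T)$ gives $V(t)\ge cm\,(t(T-t))^\sigma$ for every $T$. Hence $m=0$, and the convergence holds in the weighted $L^1$ space.

Thus $V$ is nonnegative, $\sigma$-harmonic in $(0,+\infty)$, zero in $(-\infty,0)$, and bounded near $0$. By the Martin representation~\cite{BKK}, it is a multiple of $t_+^\sigma$. Monotonicity makes the convergence locally uniform, and $V(1)=1$.
\end{proof}

\subsection{Uniqueness and existence of the profile}

\begin{proof}[Proof of Theorem~\ref{T4}]
Only uniqueness and existence for $j>0$ remain to be proved.

Let $v_1,v_2$ be two profiles with the same jump. Up to exchanging them, there is a sequence $R_k\to+\infty$ with $v_1(R_k)\le v_2(R_k)$. Fix $\lambda>1$ and let $\tilde v:=\lambda v_2(\cdot/\lambda)$, which is also a solution. By Lemma~\ref{RV}, along a subsequence and in both senses stated there,
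$$W_k:=\frac{(\tilde v-v_1)(R_k\,\cdot)}{v_2(R_k)}\to a\,t_+^\sigma,\qquad a\ge\lambda^{1-\sigma}-1>0.$$
Suppose that $v_1>\tilde v$ somewhere. For $k$ large, $v_1-\tilde v$ has a positive maximum $m_k$ in $[0,R_k]$, at a point $t_k$. We have $t_k>0$, because $\tilde v(0^+)=\lambda j>j$, and $t_k=o(R_k)$.

We subtract the equations of $v_1$ and of $\tilde v+m_k$ at $t_k$. Since $v_1\le\tilde v+m_k$ in $(-\infty,R_k]$, we get
$$0\ge\int_{R_k}^\infty\int_{v_1(t)}^{\tilde v(t)}\mathsf K\big(t-t_k,r-v_1(t_k)\big)\,dr\,dt.$$
By~\eqref{VP}, the kernel here equals $(\mathsf K(1,0)+o(1))\,t^{-1-2\sigma}$. Dividing by $v_2(R_k)R_k^{-2\sigma}$ and passing to the limit, we find $0\ge a\int_1^\infty t^{-1-\sigma}\,dt$, a contradiction.

So $v_1\le\tilde v$, and letting $\lambda\searrow1$ we get $v_1\le v_2$. The two subgraphs are ordered and have the same trace, along which both curvatures vanish by Theorem~\ref{T2}. Hence they coincide.

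For existence, let $t\in(0,1)$ and let $u^t$ be the $s$-minimal graph in $B_9\cap\{x_n>0\}$ with exterior datum $\ell+t\chi_{B_1(-20e_n)}$. By (R4), $\ell\le u^t\le\ell+t$, so its jump $j^t$ at the origin lies in $[0,t]$. If $j^t=0$, the subgraph of $u^t$ would strictly contain that of $\ell$ and touch it at the origin. This is impossible, since its curvature vanishes there by Theorem~\ref{T2}. So $j^t>0$.

By Lemma~\ref{STRUCT}, the functions $u^t(j^t\,\cdot)/j^t$ are locally bounded and equicontinuous in the closed halfspace. As $t\searrow0$, a subsequence converges locally uniformly there. By (R4), the limit is an $s$-minimal graph with datum $\ell$ and jump $1$. Dilations give all positive jumps.
\end{proof}

\appendix

\section{Powers of a defining function}

Here we record the computation used in the barrier constructions. Similar estimates can be found in~\cite{RS17}. Let $k(y)\approx|y|^{-n-2\sigma}$ be even and homogeneous, and define $L_k$ as in (R3).

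\begin{lemma}\label{POW}
Let $\vartheta\in(0,\frac14]$ and $0<\beta\le\min\{1,\frac32\sigma\}$. Suppose that $f\in C^1(\R^n)$ and $x\in\R^n$ satisfy
$$r:=f(x)>0,\qquad|\nabla f(x)|\approx1,\qquad[\nabla f]_{C^\vartheta(\R^n)}\le N,\qquad Nr^\vartheta\le1,$$
and that $|\nabla^2f|\le Nr^{\vartheta-1}$ in $B_{cr}(x)$. Then
$$L_kf_+^\beta(x)=r^{\beta-2\sigma}\Big(a\,\mathcal A(\beta)+O\big((Nr^\vartheta)^\beta\big)\Big),$$
where $a\approx1$ and $\mathcal A(\beta)$ has the sign of $\beta-\sigma$.
\end{lemma}

\begin{proof}
Let $\tilde f(y):=f(x+ry)/r$ and $l(y):=1+\nabla f(x)\cdot y$. Integrating first along the level sets of $l$, we find $L_kl_+^\beta(0)=a\,\mathcal A(\beta)$, where
$$a:=\frac12\int_{S^{n-1}}|\nabla f(x)\cdot\theta|^{2\sigma}k(\theta)\,d\HH^{n-1}_\theta,\qquad\mathcal A(\beta):=\pv\int_\R\frac{(1+t)_+^\beta-1}{|t|^{1+2\sigma}}\,dt.$$
The function $\mathcal A$ is convex and $\mathcal A(0^+)<0$. Also $\mathcal A(\sigma)=0$, because $t_+^\sigma$ is $\sigma$-harmonic in $(0,+\infty)$. This gives the sign of $\mathcal A$.

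Near the origin, $|\tilde f_+^\beta-l_+^\beta|\le CNr^\vartheta|y|^2$. Everywhere, $|\tilde f_+^\beta-l_+^\beta|\le(Nr^\vartheta|y|^{1+\vartheta})^\beta$. Since $\beta(1+\vartheta)<2\sigma$, integrating these bounds against $k$ proves the lemma.
\end{proof}

\end{document}
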